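\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\OPT}{\texttt{OPT}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\alg}{\textsc{Persistent-Filtering}}

\title{Optimal Adaptivity for Submodular Cover\\ with the Approximation Guarantee of Greedy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper determines how many rounds of parallel value queries are needed for submodular cover. The problem asks for a smallest set on which an integer-valued monotone submodular function reaches its maximum. If no single element has value above $\Delta$, the sequential greedy algorithm gives a $1+\ln\Delta$ approximation~\cite{Wol82}.

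On $n$ elements with polynomially bounded values, earlier parallel algorithms need $\bigO(\log^2 n)$ rounds for a logarithmic ratio~\cite{FMZ19} and $\bigO(\log^3 n)$ rounds to approach the ratio of greedy~\cite{RZT22}. For submodular \emph{maximization}, amortized filtering reduces $\bigO(\log^2 n)$ rounds to $\bigO(\log n)$~\cite{BRS19a}. To our knowledge, no lower bound has excluded the same saving for cover.

We show that for $\Delta=n^{\Theta(1)}$ the adaptivity of submodular cover is $\Theta((\log n/\log\log n)^2)$. \emph{This many rounds suffice for a $(1+o(1))\ln\Delta$ approximation, even with arbitrary costs, and are necessary for any polylogarithmic approximation, even with unit costs.} For unit costs we obtain matching bounds for every $\Delta$ from a large constant to a quasi-polynomial in $n$, and every ratio from $(1+\epsilon)\ln\Delta$ to $\min\{n,\Delta\}^{1/3}$.
\end{abstract}

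\newpage

\section{Introduction}

Our subject is the adaptivity of submodular cover. We are given a monotone submodular function $f:2^N\to\mathbb{Z}_{\ge0}$ on $n$ elements, and we seek a smallest set $S$ with $f(S)=f(N)$. Set cover and its partial and capacitated variants are special cases. Wolsey~\cite{Wol82} proved that the greedy algorithm is a $1+\ln\Delta$ approximation, where $\Delta$ bounds the value of a single element. The leading constant cannot be improved in polynomial time unless P${}={}$NP~\cite{DS14}.

Greedy selects one element at a time, so it may need a linear number of rounds of queries. The number of rounds is called the \emph{adaptivity} of an algorithm~\cite{BS18}. For maximization under a cardinality constraint, $\bigO(\log n)$ rounds suffice to come arbitrarily close to the guarantee of greedy~\cite{BRS19a,EN19,FMZ19}. Balkanski, Rubinstein and Singer~\cite{BRS19a} reach this bound in two steps. They first find each block of the solution by \emph{filtering}, that is, by discarding elements that contribute little to a random set. This takes $\bigO(\log^2 n)$ rounds. They then amortize the filter over many blocks, which removes one logarithm.

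For cover, the second logarithm has remained. Suppose that $f$ has polynomially bounded values. Fahrbach, Mirrokni and Zadimoghaddam~\cite{FMZ19} obtain an $\bigO(\log n)$ approximation in $\bigO(\log^2 n)$ rounds. Ran, Zhang and Tang~\cite{RZT22} come within a factor $1+\epsilon$ of the greedy ratio in $\bigO(\log^3 n)$ rounds. We know of no lower bound beyond the $\Omega(\log n/\log\log n)$ rounds given by the technique of~\cite{BS18}. This leaves two questions:

\begin{itemize}
\item \emph{Can submodular cover, like maximization, be approximated well in $\bigO(\log n)$ rounds?}
\item \emph{If not, how many rounds does it take to match the greedy algorithm, and how many can be saved by accepting a worse ratio?}
\end{itemize}

The first answer is no, and the following theorem gives the second.

\begin{theorem*}
Fix constants $\epsilon,\kappa>0$. Let $n$ and $\Delta$ be sufficiently large, with $\log\Delta\le(\log n)^{\kappa}$, and let $(1+\epsilon)\ln\Delta\le\alpha\le\min\{n,\Delta\}^{1/3}$. The number of adaptive rounds needed for an $\alpha$-approximation to submodular cover is
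\[
\Theta\left(\frac{\log\Delta}{\log\alpha}\cdot\frac{\log n}{\log(\alpha\log n)}\right).
\]
The algorithm succeeds with probability $1-o(1)$. The lower bound holds for randomized algorithms with any constant success probability and unlimited computation.
\end{theorem*}

For $\Delta=n^{\Theta(1)}$ and polylogarithmic $\alpha$, the bound is $\Theta((\log n/\log\log n)^2)$. In this range the algorithm also handles arbitrary costs. Up to $\log\log n$ factors, cover therefore needs quadratically more rounds than maximization. Our bounds apply as well to larger $\Delta$, and to costs when $\Delta=n^{o(1)}$, but we do not claim that they match there.

\subsection{Technical overview}

A parallel greedy algorithm keeps a threshold $\theta$ and adds blocks that gain at least $\theta$ per element. It lowers $\theta$ by a constant factor once no element reaches the threshold. There are $\log\Delta$ thresholds, and filtering at each one takes $\log n$ rounds.

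We start from the central observation of~\cite{BRS19a}. If a random set is not worth adding, then it can hide only a small part of the value of the optimal solution. Valuable optimal elements thus survive a filter based on that set, and the state of the filter remains useful after the solution has grown. In~\cite{BRS19a} this holds during an \emph{epoch}, in which the residual value changes by a small constant factor. Afterwards the filter is restarted.

In Section~\ref{sec:alg} we use a filter that is never restarted. It discards nothing, and instead multiplies the sampling weight of each survivor by $K=(\log n)^{\Omega(1)}$. We can afford this factor because, whenever the survivors have weight above $K^{-3}$, the random set is likely to contain a block worth adding. An element can then survive only $\bigO(\log n/\log\log n)$ filtering steps in a row. This saves one $\log\log$ factor.

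The second factor comes from lowering the threshold on a fixed schedule, without waiting for the filter to finish. The threshold may fall by a polylogarithmic factor before a good element is found, and in the meantime the algorithm buys elements that are far from the greedy choice. However, each optimal element survives in only a small fraction of the steps of the \emph{whole execution}. Charged to the optimal elements, these mistakes affect only lower order terms of the ratio.

In Section~\ref{sec:lb} we prove that no further amortization is possible. A random chain of nested sets forces $b$ rounds of filtering, one for each set. We combine $q$ independent chains so that they cannot be explored in parallel. The residual value is a maximum of $q$ terms with geometrically decreasing slopes, and each term masks all later ones until its own chain has been learned. This forces $qb$ rounds, where $q$ and $b$ are the two factors in the theorem.

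\subsection{Paper organization}

Related work and notation complete this section. Section~\ref{sec:alg} presents the algorithm \alg. Section~\ref{sec:lb} proves the lower bound and derives the main theorem. Appendix~\ref{sec:full} removes the assumption that the optimal cost is approximately known, and Appendix~\ref{sec:large} treats large approximation ratios.

\subsection{Related work}

\paragraph{Adaptivity.}
Balkanski and Singer~\cite{BS18} introduced the model and proved that a constant approximation for maximization needs $\Omega(\log n/\log\log n)$ rounds. Li, Liu and Vondr\'ak~\cite{LLV20} proved larger lower bounds for ratios that tend to $1-1/e$. Those bounds concern very accurate solutions, whereas ours allows a polylogarithmic or larger loss.

\paragraph{Parallel covering.}
For explicitly given set systems, parallel versions of greedy go back to Berger, Rompel and Shor~\cite{BRS94} and Rajagopalan and Vazirani~\cite{RV98}. In the value oracle model the closest results are those of~\cite{FMZ19,RZT22} described above. For general $Q=f(N)$, the algorithm of~\cite{FMZ19} has expected ratio $\bigO(\log Q)$ and uses $\bigO(\log(n\log Q)\log Q)$ rounds. The algorithm of~\cite{RZT22} allows costs. Covering has also been studied with other kinds of rounds, such as message passing in a network~\cite{KMW16} and observation of stochastic items~\cite{AAK19}.

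\paragraph{Origins of the techniques.}
The filter, its analysis through ordered marginal contributions of the optimal elements, and the idea of amortizing it come from~\cite{BRS19a}. Reading a block off a random sequence is the adaptive sequencing technique of~\cite{BRS19b}. Increasing the weights of the elements that a sample fails to handle, provided their total weight is small, is Clarkson's method~\cite{Cla95}. Mixing with the uniform distribution follows Herbster and Warmuth~\cite{HW98}. Appendix~\ref{sec:large} is an application of sample-and-prune~\cite{KMVV15}.

In the lower bound, a single chain is a layered construction in the style of~\cite{KUW88,BS18}. Nemirovski~\cite{Nem94} used a maximum of shifted terms to hide information in parallel convex optimization. Chakrabarty, Graur, Jiang and Sidford~\cite{CGJS22} chained instances at geometrically decreasing scales for submodular minimization. Our construction keeps the ratio between consecutive scales independent of $n$, which is what lets the two logarithms multiply.

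\subsection{Basic definitions and notation}

\paragraph{Submodular cover.}
We write $f_S(Y)=f(S\cup Y)-f(S)$, and abbreviate $\{a\}$ to $a$. Throughout, $f$ is integer-valued with $f(\emptyset)=0$ and $f(a)\le\Delta$ for all $a$. It is monotone and submodular, meaning that $f_S(a)\ge f_{S'}(a)\ge0$ for all $S\subseteq S'$ and $a\in N$. The \emph{residual} of $S$ is $\rho(S)=f(N)-f(S)$, and $S$ is a \emph{cover} if $\rho(S)=0$. Each element has a known cost $c_a>0$, which is $1$ unless costs are mentioned. For a vector $x\in\mathbb{R}^N$ we write $x(S)=\sum_{a\in S}x_a$. The minimum cost of a cover is $\OPT$. An $\alpha$-approximation is a cover of cost at most $\alpha\cdot\OPT$.

\paragraph{Adaptivity.}
An algorithm accesses $f$ only by asking for values of sets. It is \emph{$r$-adaptive} if it asks its queries in at most $r$ batches of polynomial size, where each batch depends only on the algorithm's random bits and on the answers to earlier batches. All $o(1)$ terms refer to $n\to\infty$.

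\section{\alg: An $\bigO((\log n/\log\log n)^2)$-adaptive Algorithm}
\label{sec:alg}

In this section we allow costs, and we assume that we are given numbers $v,c_{\min},c_{\max}$ such that
\begin{equation}
\label{eq:promise}
\text{some cover $O$ has } c(O)\le v,
\qquad\text{and}\qquad
\frac{v}{2n}\le c_{\min}\le c_a\le c_{\max}\ \text{ for all } a\in N.
\end{equation}
Appendix~\ref{sec:full} shows how to arrange this with $v\le2\,\OPT$. We let $\Lambda=\Delta c_{\max}/c_{\min}$, so that $\Lambda=\Delta$ for unit costs. The adaptivity in the section title is the one obtained for $\Lambda=n^{\Theta(1)}$.

\subsection{Description of the algorithm}

Let $n\ge16$ and $K=\max\{4,(\ln n)^{1/7}\}$. The algorithm has one free parameter $\lambda$, with $2\le\lambda\le\min\{K,\Lambda\}$, which sets the speed of the threshold. Define
\[
s=\frac{v}{K^2},\qquad
u=\frac{s}{8K^3},\qquad
h=\left\lceil\frac{8\ln n}{\ln K}\right\rceil,\qquad
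\eta=\lambda^{1/h}-1,\qquad
T=\lceil h\log_\lambda\Lambda\rceil .
\]
The thresholds are $\theta_i=(\Delta/c_{\min})(1+\eta)^{-i}$. They fall by a factor $\lambda$ every $h$ steps, and $\theta_T\le1/c_{\max}$. Since $e^x-1\le2x$ on $[0,1]$, we have
\begin{equation}
\label{eq:eta}
\eta h\le2\ln\lambda,\qquad
\eta\le\frac{\ln^2K}{4\ln n}\le\frac1K,\qquad
\eta T\le2\ln\Lambda+1 .
\end{equation}

The algorithm keeps a solution $S$ and a probability distribution $p$ on $N$. An element is \emph{light} if $c_a<u$. A \emph{draw} returns each light element $a$ with probability $sp_a/(nc_a)$, and otherwise returns nothing. By~\eqref{eq:promise} these probabilities sum to at most $2/K^2<1$. The random set $R$ consists of the results of $n$ independent draws, so $\E[c(R)]\le s$.

A set $Y$ is a \emph{good block} at threshold $\theta$ if
\[
f_S(Y)\ge\theta\cdot\max\{c(Y),u\}.
\]
In each iteration the algorithm looks for a good block. If it finds none, it tries to filter.

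\begin{algorithm}[H]
\caption{\alg}
\begin{algorithmic}
\STATE $S\leftarrow\emptyset$, \ $i\leftarrow0$, \ $p_a\leftarrow1/n$ for all $a\in N$
\WHILE{$i<T$}
  \STATE Make $n$ independent draws $a_1,\dots,a_n$
  \STATE $R^j\leftarrow$ the set of elements returned by the first $j$ draws, \ $R\leftarrow R^n$
  \STATE $B\leftarrow\{a_j : \text{draw $j$ is nonempty and } f_{S\cup R^{j-1}}(a_j)\ge\theta_ic_{a_j}\}$
  \STATE $X\leftarrow\{a\in N : f_{S\cup R}(a)\ge\theta_ic_a\}$
  \IF{$R$ or some singleton is a good block at threshold $\theta_i$}
    \STATE add one such block to $S$ \hfill (adding step)
  \ELSIF{$c(B)\ge u$}
    \STATE $S\leftarrow S\cup B$ \hfill (adding step)
  \ELSIF{$c(R)\le4s$ and $p(X)\le K^{-3}$}
    \STATE multiply $p_a$ by $K$ for all $a\in X$, and rescale $p$ to sum to $1$ \hfill (filtering step $i$)
    \STATE $p_a\leftarrow(1-K^{-2})\,p_a+K^{-2}/n$ for all $a\in N$
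    \STATE $i\leftarrow i+1$
  \ENDIF
\ENDWHILE
\STATE Fix an order on $N$, and let $N_{<a}$ be the set of elements before $a$
\RETURN $S\cup\{a : f_{S\cup N_{<a}}(a)>0\}$
\end{algorithmic}
\end{algorithm}

An iteration that neither adds nor filters is \emph{idle}. Every iteration is one round of $\bigO(n)$ queries, namely the sets $S\cup R^j$, $S\cup a$ and $S\cup R\cup a$. The last line takes one more round.

A repeated draw has marginal contribution zero, so no element enters $B$ twice. Submodularity then gives $f_S(B)\ge\theta_ic(B)$. Hence every adding step adds a good block.

\subsection{Analysis}

We denote by $S_i,R_i,X_i$ the sets $S,R,X$ at filtering step $i$, for $0\le i<T$. An element \emph{survives} step $i$ if it lies in $X_i$. The analysis rests on two facts: every element survives rarely, and the optimal elements that survive are not much more valuable than the threshold. Both hold for every outcome of the draws. Randomness affects only the number of idle iterations.

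\subsubsection{Bounding how often an element survives}

\begin{lemma}
\label{lem:survive}
Among any $\ell$ consecutive filtering steps, an element survives at most $h/4+3\ell/K^2$ times. In particular, it survives at most half of any $h$ consecutive filtering steps.
\end{lemma}
\begin{proof}
Let $\gamma=K^{-2}$. At all times $\gamma/n\le p_a\le1$. In a filtering step, the rescaling divides by $1+(K-1)p(X)\le1+\gamma$. The step therefore multiplies $p_a$ by at least $(1-\gamma)/(1+\gamma)\ge e^{-3\gamma}$, and by at least $Ke^{-3\gamma}$ if $a$ survives. Other iterations leave $p$ unchanged. If $a$ survives $t$ of the $\ell$ steps, then
\[
K^te^{-3\gamma\ell}\le n/\gamma\le n^2 .
\]
Thus $t\le(2\ln n+3\gamma\ell)/\ln K\le h/4+3\ell/K^2$. The second claim follows from $K\ge4$.
\end{proof}

\subsubsection{Bounding the value of the optimal elements}

Order the cover $O$ arbitrarily, and let $O_{<o}$ be the set of its elements before $o$. The \emph{share} of $o\in O$ is
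\[
w_o(S)=f_{S\cup O_{<o}}(o).
\]
Shares are nonnegative integers that do not increase as $S$ grows, and $w_o(S)\le f_S(o)\le\Delta$. Since $O$ is a cover, $\sum_{o\in O}w_o(S)=\rho(S)$.

The random set at step $i$ hides an amount $d_{o,i}=w_o(S_i)-w_o(S_i\cup R_i)\ge0$ of the share of $o$. As in~\cite{BRS19a}, little is hidden because this set was not worth adding. Indeed, $R_i$ is not a good block and $\max\{c(R_i),u\}\le4s$, so
\begin{equation}
\label{eq:hidden}
\sum_{o\in O}d_{o,i}=f_{S_i}(R_i)\le4s\theta_i .
\end{equation}
Let $\phi(x)=\min\{x,\Delta\}$ for $x>1$, and $\phi(x)=0$ for $x\le1$. If $o$ does not survive step $i$, then $w_o(S_i\cup R_i)$ is an integer that is less than $\theta_ic_o$ and at most $\Delta$. Therefore
\begin{equation}
\label{eq:nonsurvivor}
w_o(S_i)\le\phi(\theta_ic_o)+d_{o,i}\qquad\text{for all } o\in O\setminus X_i .
\end{equation}
To bound the share of a survivor, we look back at the recent steps in which it did not survive.

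\begin{lemma}
\label{lem:residual}
At every filtering step $i$,
\[
\rho(S_i)\le\sum_{o\in O}\phi(\theta_ic_o)+\lambda\theta_i\,c(O\cap X_i)+12\lambda s\theta_i .
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}
\label{eq:survivor}
\sum_{o\in O\cap X_i}w_o(S_i)\le\lambda\theta_i\,c(O\cap X_i)+8\lambda s\theta_i .
\end{equation}
If $i<h$, this holds because $w_o(S_i)\le\Delta\le\theta_0c_o\le\lambda\theta_ic_o$.

Otherwise let $I=\{i-h,\dots,i-1\}$, so that $\theta_j\le\lambda\theta_i$ for all $j\in I$. Fix $o\in O$. By Lemma~\ref{lem:survive}, there are at least $h/2$ steps $j\in I$ with $o\notin X_j$. For each of them, \eqref{eq:nonsurvivor} gives
\[
w_o(S_i)\le w_o(S_j)\le\lambda\theta_ic_o+d_{o,j}.
\]
We average over these steps. Since every $d_{o,j}$ is nonnegative, we obtain
\[
w_o(S_i)\le\lambda\theta_ic_o+\frac2h\sum_{j\in I}d_{o,j}.
\]
By~\eqref{eq:hidden}, the last term summed over all $o\in O$ is at most $\frac2h\sum_{j\in I}4s\theta_j\le8\lambda s\theta_i$. This proves~\eqref{eq:survivor}.

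By~\eqref{eq:hidden} and~\eqref{eq:nonsurvivor}, the shares of $O\setminus X_i$ sum to at most $\sum_{o\in O}\phi(\theta_ic_o)+4s\theta_i$. Adding~\eqref{eq:survivor} completes the proof.
\end{proof}

\subsubsection{Bounding the cost of the solution}

The middle term of Lemma~\ref{lem:residual} can be large at a single step. We amortize it over the whole execution, using Lemma~\ref{lem:survive} a second time.

\begin{lemma}
\label{lem:cost}
Let $\Gamma=c(O)\ln\Delta+v\left(31\ln\Lambda/K+6\lambda\ln\lambda\right)$. Every terminating execution returns a cover of cost at most $\Gamma$ and makes at most $\Gamma/u$ adding steps.
\end{lemma}
\begin{proof}
Write $\rho_i=\rho(S_i)$ and $\rho_{-1}=f(N)$. The loop ends with $S=S_{T-1}$. The marginal contributions $f_{S\cup N_{<a}}(a)$ in the last line are nonnegative integers that sum to $\rho_{T-1}$. By submodularity, the elements with positive contribution complete $S$ to a cover. There are at most $\rho_{T-1}$ of them, so they cost at most $c_{\max}\rho_{T-1}\le\rho_{T-1}/\theta_T$.

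Charge $\max\{c(Y),u\}$ for each block $Y$ added in the loop. The blocks are good, so the charges at threshold $\theta_i$ total at most $(\rho_{i-1}-\rho_i)/\theta_i$. Both claims follow once we show that $\Gamma$ is an upper bound on
\begin{equation}
\label{eq:abel}
\sum_{i=0}^{T-1}\frac{\rho_{i-1}-\rho_i}{\theta_i}+\frac{\rho_{T-1}}{\theta_T}
=\frac{f(N)}{\theta_0}+\eta\sum_{i=0}^{T-1}\frac{\rho_i}{\theta_i}.
\end{equation}
We have $f(N)\le\Delta|O|\le\theta_0c(O)$. For the sum on the right we apply Lemma~\ref{lem:residual} and bound its three terms in turn.

For the first term, fix $o\in O$. At most $1+\ln\Delta/\ln(1+\eta)$ steps have $1<\theta_ic_o\le\Delta$, and at each of them $\phi(\theta_ic_o)/\theta_i=c_o$. Over the steps with $\theta_ic_o>\Delta$, the values $\phi(\theta_ic_o)/\theta_i=\Delta/\theta_i$ form a geometric sequence with sum at most $c_o(1+\eta)/\eta$. The other steps contribute nothing. Using $\ln(1+\eta)\ge\eta/(1+\eta)$ and~\eqref{eq:eta},
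\[
\eta\sum_{i=0}^{T-1}\sum_{o\in O}\frac{\phi(\theta_ic_o)}{\theta_i}
\le c(O)\left(\Big(1+\frac1K\Big)\ln\Delta+2\right).
\]
For the second term, Lemma~\ref{lem:survive} with $\ell=T$, together with~\eqref{eq:eta} and $\lambda\le K$, gives
\[
\eta\lambda\sum_{i=0}^{T-1}c(O\cap X_i)
\le\eta\lambda\,c(O)\left(\frac h4+\frac{3T}{K^2}\right)
\le c(O)\left(\frac{\lambda\ln\lambda}{2}+\frac{3(2\ln\Lambda+1)}{K}\right).
\]
The third term contributes $12\lambda s\eta T\le12v(2\ln\Lambda+1)/K$.

Since $c(O)\le v$, $\Delta\le\Lambda$ and $K\ge4$, the quantity~\eqref{eq:abel} is at most
\[
c(O)\ln\Delta+v\left(\frac{31\ln\Lambda}{K}+\frac{\lambda\ln\lambda}{2}+7\right).
\]
This is at most $\Gamma$ because $\lambda\ge2$.
\end{proof}

\subsection{The adaptivity of \alg}

There are exactly $T$ filtering steps, and Lemma~\ref{lem:cost} bounds the number of adding steps. It remains to count the idle iterations. If the survivors have large weight, then every draw had a fair chance of entering $B$, and so $B$ is likely to be large.

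\begin{lemma}
\label{lem:idle}
Conditioned on any history, an iteration is idle with probability at most $1/2$.
\end{lemma}
\begin{proof}
Let $\theta$ be the current threshold. If some singleton is a good block, the iteration is not idle. Otherwise every element with $f_S(a)\ge\theta c_a$ is light. The sets $X^j=\{a:f_{S\cup R^j}(a)\ge\theta c_a\}$ then consist of light elements, and $X^0\supseteq\dots\supseteq X^n=X$.

Let $Z_j=c_{a_j}$ if draw $j$ returns an element of $X^{j-1}$, and let $Z_j=0$ otherwise. Then $0\le Z_j<u$ and $\sum_jZ_j=c(B)$. By the definition of a draw,
\[
\E[Z_j\mid a_1,\dots,a_{j-1}]=\frac sn\,p(X^{j-1}).
\]
Let $J$ be the first index with $Z_1+\dots+Z_J\ge u$, or $J=n$ if there is none. The event $J\ge j$ depends only on the first $j-1$ draws. Hence the variable $W=\frac sn\sum_{j\le J}p(X^{j-1})$ satisfies
\[
\E[W]=\E\Big[\sum_{j\le J}Z_j\Big]\le2u .
\]
If $c(B)<u$ and $p(X)>K^{-3}$, then $J=n$ and $W>s/K^3=8u$. By Markov's inequality this has probability at most $1/4$. The only other way to be idle is to have $c(R)>4s$, which also has probability at most $1/4$.
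\end{proof}

\begin{lemma}
\label{lem:rounds}
With probability $1-o(1)$, \alg\ terminates within $\bigO(T)$ rounds.
\end{lemma}
\begin{proof}
Each adding step lowers the integer $\rho(S)$, so by Lemma~\ref{lem:idle} the algorithm terminates almost surely. By Lemma~\ref{lem:cost}, the number of adding steps is at most
\[
\Gamma/u=8K^5\,\Gamma/v=\bigO(K^5\ln\Lambda+K^6\ln K).
\]
Since $\lambda\le\min\{K,\Lambda\}$, we have $T\ge h$ and $T\ge h\ln\Lambda/\ln K$. Also $h=\Omega(K^7/\ln K)$. So the number of iterations that are not idle is at most a fixed number $T'$ with $T\le T'=\bigO(T)$. By Lemma~\ref{lem:idle} and the Chernoff bound, the loop lasts more than $4T'$ iterations with probability $e^{-\Omega(T')}=o(1)$.
\end{proof}

\paragraph{Main result for \alg.}
Lemmas~\ref{lem:cost} and~\ref{lem:rounds} give the following theorem once $\bigO(\log n)$ guesses of $v$ are run in parallel. The details are in Appendix~\ref{sec:full}.

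\begin{theorem}
\label{thm:upper}
Let $K=\max\{4,(\ln n)^{1/7}\}$. There are algorithms for submodular cover that make $\bigO(n\log n)$ queries per round, always return a cover, and have the following approximation ratios with probability $1-o(1)$.
\begin{enumerate}
\item For unit costs and any $2\le\lambda\le\min\{K,\Delta\}$, the ratio is $(1+62/K)\ln\Delta+12\lambda\ln\lambda$ and the adaptivity is $\bigO\big(\frac{\log\Delta}{\log\lambda}\cdot\frac{\log n}{\log\log n}\big)$.
\item For arbitrary costs, the ratio is $\ln\Delta+\bigO(\ln(n\Delta)/K)$ and the adaptivity is $\bigO\big(\frac{\log(n\Delta)\log n}{(\log\log n)^2}\big)$.
\end{enumerate}
\end{theorem}

\section{Chained Epochs: A Matching Lower Bound}
\label{sec:lb}

We now construct instances with unit costs that consist of $q$ epochs, each of which needs $b$ rounds. No work on an epoch can be done before the previous one is finished.

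\subsection{Description of the instance}

Given $n$, $\Delta\ge2$ and $\alpha\ge1$, define
\begin{gather*}
A=\lceil3\alpha\log_2^2\Delta\rceil,\qquad
q=\lfloor\log_{A+1}\Delta\rfloor,\qquad
\tau=\lceil\log_2^2n\rceil,\qquad
P=\tau\lceil\log_2n\rceil,\\
M_j=(q+2-j)AP\quad(1\le j\le q+1),\qquad
L=2M_1,\qquad
b=\lfloor\log_L\sqrt n\rfloor .
\end{gather*}
We assume that $q,b\ge1$. Note that $(b+1)\tau\le P$ and $q\le L\le\sqrt n$.

Independently for each epoch $j\in\{1,\dots,q\}$, we choose a random chain
\[
N=X_{j,0}\supseteq X_{j,1}\supseteq\dots\supseteq X_{j,b},
\]
in which $X_{j,\ell}$ keeps each element of $X_{j,\ell-1}$ independently with probability $1/L$. For $1\le\ell\le b$ let
\[
r_{j,\ell}(S)=\sum_{k=0}^{\ell-1}\min\big\{\tau,\ |S\cap(X_{j,k}\setminus X_{j,k+1})|\big\}+|S\cap X_{j,\ell}| .
\]
This is the rank function of a partition matroid, so it is submodular with marginal contributions in $\{0,1\}$. The instance uses $r_{j,b}$. The function $r_{j,\ell}$ describes how $r_{j,b}$ appears in the $\ell$th round of the epoch. We define
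\begin{gather*}
g_j(S)=(A+1)^{q-j}\big(M_j-A\,r_{j,b}(S)-|S|\big),\\
g(S)=\max\{0,g_1(S),\dots,g_q(S)\},\qquad f(S)=g(\emptyset)-g(S).
\end{gather*}
Every set with at least $M_1$ elements has $g(S)=0$. In particular $g(N)=0$, so $g$ is the residual of $f$. The value $g(\emptyset)=(A+1)^{q-1}M_1$ does not depend on the chains, so querying $f$ is equivalent to querying $g$.

\subsection{Analysis}

The decreasing slopes $(A+1)^{q-j}$ make $f$ submodular. The decreasing offsets $M_j$ hide the later epochs. We verify these two properties in turn.

\subsubsection{Submodularity and the optimal cover}

\begin{lemma}
\label{lem:valid}
The function $f$ is integer-valued, monotone and submodular, and $f(a)\le\Delta$ for all $a\in N$. With probability $1-o(1)$, we have $\OPT\le q(q+1)P$.
\end{lemma}
\begin{proof}
Adding a new element to a set lowers $g_j$ by either $(A+1)^{q-j}$ or $(A+1)^{q-j+1}$. So $g$ is non-increasing, and one element lowers it by at most $(A+1)^q\le\Delta$. Integrality is clear.

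Set $g_{q+1}=0$. Each $g_j$ is supermodular, and by the previous paragraph $g_j-g_k$ is non-increasing whenever $j\le k$. A standard argument (see~\cite{Lov83}) now shows that the maximum is supermodular. Given two sets, name them $S$ and $S'$ so that $g(S)=g_j(S)$ and $g(S')=g_k(S')$ with $j\le k$. Then
\begin{align*}
g(S)+g(S')&=g_k(S)+g_k(S')+(g_j-g_k)(S)\\
&\le g_k(S\cup S')+g_k(S\cap S')+(g_j-g_k)(S\cap S')\\
&=g_k(S\cup S')+g_j(S\cap S')\ \le\ g(S\cup S')+g(S\cap S').
\end{align*}
Hence $f$ is submodular.

The size of $X_{j,b}$ is binomial with mean $n/L^b\ge\sqrt n\ge2(q+1)P$. By the Chernoff bound, with probability at least $1-qe^{-\sqrt n/8}$ each of these $q$ sets has at least $(q+1)P$ elements. Let $S$ consist of $(q+1)P$ elements from each. Then $A\,r_{j,b}(S)\ge M_1$ for every $j$, so $S$ is a cover.
\end{proof}

\subsubsection{Bounding what one round reveals}

List the random sets in the order $X_{1,1},\dots,X_{1,b},X_{2,1},\dots,X_{q,b}$, and call them $Y_1,\dots,Y_{qb}$. For $Y_t=X_{j,\ell}$, define
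\[
g^{(t)}(S)=\max\Big\{0,\ g_1(S),\dots,g_{j-1}(S),\ (A+1)^{q-j}\big(M_j-A\,r_{j,\ell}(S)-|S|\big)\Big\}.
\]
This function depends only on $Y_1,\dots,Y_t$. We call $S$ \emph{$t$-typical} if $|S|\ge M_1$ or $|S\cap Y_t|\le\tau$.

\begin{lemma}
\label{lem:typical}
If $S$ is $t$-typical, then $g(S)=g^{(t)}(S)$. If $S$ is also a cover, then $|S|\ge AP$.
\end{lemma}
\begin{proof}
If $|S|\ge M_1$, then both functions are zero and $|S|\ge AP$. Otherwise $|S\cap X_{j,\ell}|\le\tau$, where $Y_t=X_{j,\ell}$. No layer inside $X_{j,\ell}$ then exceeds its cap $\tau$, so
\[
r_{j,b}(S)=r_{j,\ell}(S)\le(\ell+1)\tau\le P .
\]
It follows that $g^{(t)}(S)=\max\{0,g_1(S),\dots,g_j(S)\}$. Since $M_j-AP=M_{j+1}$, it also follows that
\begin{equation}
\label{eq:mask}
g_j(S)\ge(A+1)^{q-j}\,(M_{j+1}-|S|).
\end{equation}
For $j<k\le q$ we have $g_k(S)\le(A+1)^{q-k}(M_{j+1}-|S|)$. If $g_k(S)$ is positive, then it is at most $g_j(S)$ by~\eqref{eq:mask}. So the later terms do not affect the maximum, and $g(S)=g^{(t)}(S)$.

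A cover has $g_j(S)\le0$, and then~\eqref{eq:mask} gives $|S|\ge M_{j+1}\ge AP$.
\end{proof}

\begin{lemma}
\label{lem:likely}
A set $S$ that is determined by $Y_1,\dots,Y_{t-1}$ is $t$-typical with probability at least $1-2^{-\tau}$.
\end{lemma}
\begin{proof}
Condition on $Y_1,\dots,Y_{t-1}$, and suppose that $|S|<M_1$. The elements of $S$ belong to $Y_t$ independently, each with probability at most $1/L$. So the probability that some $\tau$ of them belong to $Y_t$ is at most $(M_1/L)^\tau=2^{-\tau}$.
\end{proof}

\subsection{Main result}

\begin{theorem}
\label{thm:lower}
Suppose that $q,b\ge1$. On the random instance above, any randomized algorithm that makes at most $2^{\tau/2}$ queries in fewer than $qb$ rounds returns an $\alpha$-approximation with probability $o(1)$.
\end{theorem}
\begin{proof}
By averaging over its random bits, we may assume that the algorithm is deterministic. We may also assume that it uses exactly $qb-1$ rounds, and we regard its output as a single query in round $qb$.

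Consider a simulated execution in which the queries of round $t$ are answered by $g^{(t)}$. In this execution the queries of round $t$ are determined by $Y_1,\dots,Y_{t-1}$. We stop the simulation if it exceeds the query budget. By Lemma~\ref{lem:likely} and a union bound, with probability at least $1-qb\cdot2^{-\tau/2}=1-o(1)$, every query of every round $t$ is $t$-typical.

On this event, Lemma~\ref{lem:typical} shows that all simulated answers are the true ones. The simulated and real executions therefore coincide. By the same lemma, the output is either not a cover or has at least $AP$ elements. Since $q\le\log_2\Delta$, we have $A\ge3\alpha q^2>\alpha q(q+1)$. So by Lemma~\ref{lem:valid}, $AP>\alpha\cdot\OPT$ with probability $1-o(1)$.
\end{proof}

The budget $2^{\tau/2}=n^{\Omega(\log n)}$ exceeds every polynomial. We can now combine the two bounds.

\begin{proof}[Proof of the main theorem]
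Recall that $\log\Delta\le(\log n)^\kappa$ and $(1+\epsilon)\ln\Delta\le\alpha\le\min\{n,\Delta\}^{1/3}$.

For the lower bound, we have $A=\bigO(\alpha\log^2\Delta)$ and $L=\bigO(\alpha\log^3\Delta\log^3n)$. For large $n$ and $\Delta$ this gives $A+1\le\Delta$ and $L\le\sqrt n$, so $q,b\ge1$. Since $\alpha\ge\ln\Delta$, we get
\[
q=\Omega\left(\frac{\log\Delta}{\log\alpha}\right),\qquad
b=\Omega\left(\frac{\log n}{\log(\alpha\log n)}\right),
\]
and Theorem~\ref{thm:lower} applies.

For the upper bound, suppose first that $\alpha\le(\ln n\ln\Delta)^3$. Then $\log(\alpha\log n)=\Theta(\log\log n)$. We use the first part of Theorem~\ref{thm:upper} with $\lambda=\min\{K,\sqrt\alpha\}$. Here $\log\lambda=\Omega(\log\alpha)$, so the adaptivity is as claimed. The ratio is at most
\[
\frac{1+62/K}{1+\epsilon}\,\alpha+6\sqrt\alpha\ln\alpha,
\]
which is at most $\alpha$ when $n$ and $\Delta$ are large. The case $\alpha>(\ln n\ln\Delta)^3$ is Lemma~\ref{lem:large} in Appendix~\ref{sec:large}.
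\end{proof}

When $\Delta=n^{\Theta(1)}$, the second part of Theorem~\ref{thm:upper} gives ratio $(1+o(1))\ln\Delta$ in $\bigO((\log n/\log\log n)^2)$ rounds for arbitrary costs. By Theorem~\ref{thm:lower}, this adaptivity is optimal as well.

\newpage
\appendix

\section*{Appendix}

\section{The Full Algorithm}
\label{sec:full}

\subsection{Description of the full algorithm}

\paragraph{Guessing the optimal cost.}
If $f(N)=0$ we return the empty set. Otherwise we sort the elements by increasing cost and query all prefixes in one round. Let $c^\star$ be the cost of the last element of the shortest prefix that is a cover. Every cover contains this element or a later one, so $c^\star\le\OPT\le nc^\star$. We try the guesses $v=2^ic^\star$ for $0\le i\le\lceil\log_2n\rceil$ in parallel. One of them is \emph{correct}, meaning that $\OPT\le v\le2\,\OPT$.

\paragraph{Unit costs.}
Every guess has $v\le2n$. We run \alg\ with $c_{\min}=c_{\max}=1$, so that $\Lambda=\Delta$. Its output is the candidate for this guess.

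\paragraph{Arbitrary costs.}
For a guess $v$, let
\[
C_v=\{a:c_a<v/(2n)\},\qquad N_v=\{a:v/(2n)\le c_a\le v\}.
\]
We run \alg\ on the function $f^v(Y)=f_{C_v}(Y\cap N_v)$. Elements outside $N_v$ contribute nothing to $f^v$, and we reset their costs to $v$ for this run. We take $c_{\min}=v/(2n)$, $c_{\max}=v$ and $\lambda=K$, so that $\Lambda=2n\Delta$. If the run returns $Y$, the candidate is $C_v\cup(Y\cap N_v)$.

\paragraph{Output.}
We abort any run that exceeds the round bound of Lemma~\ref{lem:rounds}. In one last round we test which candidates are covers of $f$. We return the cheapest one, or $N$ if there is none.

\subsection{Analysis of the full algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are $\bigO(\log n)$ runs, each making $\bigO(n)$ queries per round. The number of rounds is $\bigO(T)=\bigO\big(\frac{\log\Lambda}{\log\lambda}\cdot\frac{\log n}{\log\log n}\big)$, which gives both adaptivity bounds. Now consider a correct guess $v$ and an optimal cover $O^\star$.

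With unit costs, \eqref{eq:promise} holds for $O=O^\star$. By Lemmas~\ref{lem:cost} and~\ref{lem:rounds}, with probability $1-o(1)$ the run finishes and returns a cover of size at most
\[
\OPT\cdot\ln\Delta+2\,\OPT\left(31\ln\Delta/K+6\lambda\ln\lambda\right).
\]

With arbitrary costs, $O^\star\subseteq C_v\cup N_v$ because $v\ge\OPT$. Hence $f^v(N)=f(N)-f(C_v)$, and~\eqref{eq:promise} holds for $f^v$ with $O=O^\star\cap N_v$. Moreover, any cover of $f^v$ yields a candidate that covers $f$. We have $c(C_v)\le v/2\le\OPT$. By the same two lemmas, with probability $1-o(1)$ the ratio is at most
\[
1+\ln\Delta+62\ln(2n\Delta)/K+12K\ln K=\ln\Delta+\bigO(\ln(n\Delta)/K).\qedhere
\]
\end{proof}

\section{Large Approximation Ratios}
\label{sec:large}

When $\alpha$ exceeds a suitable polylogarithm, we can afford to buy every random set. The sample-and-prune method of~\cite{KMVV15} then meets the lower bound without amortization.

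\begin{lemma}
\label{lem:large}
Under the assumptions of the main theorem, if $\alpha>(\ln n\ln\Delta)^3$, then an $\alpha$-approximation can be found with probability $1-o(1)$ in $\bigO(\log\Delta\log n/\log^2\alpha)$ rounds.
\end{lemma}
\begin{proof}
As in Appendix~\ref{sec:full}, we may assume that we know an integer $v$ with $\OPT\le v\le2\,\OPT$. Let $\lambda=\lceil\alpha^{1/4}\rceil$ and start from $S=\emptyset$. We use the thresholds $\theta=\Delta/\lambda^i$ for $i=1,\dots,\lceil\log_\lambda\Delta\rceil$. At each threshold we repeat the following round $\lceil3\log_\lambda n\rceil$ times. We compute $X=\{a:f_S(a)\ge\theta\}$ and, if it is nonempty, add to $S$ the results of $\lambda^2v$ independent uniform draws from $X$.

Suppose that all marginal contributions are at most $\lambda\theta$ when threshold $\theta$ starts, as is the case for the first threshold. Then $\rho(S)\le\lambda\theta v$ from that point on. So in any round, at most $\lambda v$ draws contribute $\theta$ or more to the union of $S$ and the earlier draws. Let $X'$ be the set $X$ recomputed after the round. By submodularity, each draw makes such a contribution with probability at least $\E[|X'|]/|X|$. Therefore
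\[
\lambda^2v\cdot\frac{\E[|X'|]}{|X|}\le\lambda v,
\qquad\text{that is,}\qquad
\E[|X'|]\le\frac{|X|}{\lambda}.
\]
After all the rounds at this threshold, $X$ is empty with probability at least $1-n^{-2}$. In that case the assumption holds for the next threshold.

By a union bound, with probability $1-o(1)$ all marginal contributions end below the last threshold, which is at most $1$. They are then zero, so $S$ is a cover. The number of rounds is $\bigO(\log_\lambda\Delta\cdot\log_\lambda n)$. Finally,
\[
|S|=\bigO(\lambda^2v\ln n\ln\Delta)=\bigO(\alpha^{5/6})\cdot\OPT,
\]
which is at most $\alpha\cdot\OPT$ for large $n$.
\end{proof}

\end{document}
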